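\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\GO}{\Gamma_{\mathrm O}}
\newcommand{\GH}{\Gamma_{\mathrm H}}
\newcommand{\GA}{\Gamma_{\mathrm A}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Steady and time-periodic flow of a viscous heat-conducting gas past a body at arbitrary Mach number: Wake and sonic boom at spatial infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the far field of every steady or time-periodic solution with finite Dirichlet integral to the three-dimensional Navier-Stokes-Fourier equations that tends to a uniform stream. Neither the Mach number $M>0$ nor the size of the solution is restricted. The profile is explicit. It consists of the Oseen wake, a thermal wake, and an acoustic term of order $|x|^{-5/4}$ if $M>1$ and $|x|^{-4/3}$ if $M=1$. The remainder is $O(|x|^{-3/2}\log|x|)$ in local mean.
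\end{abstract}

\section{Introduction}

We consider a viscous, heat-conducting ideal gas that streams past a bounded body in $\R^3$. Outside a ball containing the body, its density $\rho$, velocity $u$ and temperature $\theta$ satisfy
\begin{equation}\label{nsf}
\left\{\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\\
&\partial_t(\rho u)+\Div(\rho u\otimes u+pI-S)=0,\\
&\partial_t\big(\rho(c_v\theta+\tfrac12|u|^2)\big)+\Div\big(\rho(c_v\theta+\tfrac12|u|^2)u+pu-Su-\kappa\nabla\theta\big)=0,
\end{aligned}\right.
\end{equation}
together with
\begin{equation}\label{limit}
\lim_{|x|\to\infty}(\rho,u,\theta)(t,x)=(1,M\e_1,1).
\end{equation}
Here $\gamma>1$ and
\[
p=\frac{\rho\theta}{\gamma},\qquad c_v=\frac1{\gamma(\gamma-1)},\qquad
S=\mu\big(\nabla u+\nabla u^\top-\tfrac23\Div u\,I\big)+\mu_b\Div u\,I .
\]
The coefficients $\mu>0$, $\mu_b\ge0$ and $\kappa>0$ are smooth functions of $\theta$. In these units the speed of sound at infinity is $1$, so $M>0$ is the Mach number. We study solutions that are periodic in time, steady solutions being a special case. Our aim is to find their leading terms as $|x|\to\infty$.

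For an incompressible liquid the answer is known. By the work of \textsc{Finn} \cite{Finn}, \textsc{Babenko} \cite{Bab} and \textsc{Galdi} \cite{G92}, any steady flow with finite Dirichlet integral and non-zero velocity at infinity is asymptotic to the Oseen fundamental solution, however large it is. \textsc{Galdi} and \textsc{Kyed} \cite{GK} proved the time-periodic counterpart in the whole space.

For a gas, the rigorous results known to us are perturbative. \textsc{Padula} \cite{Pad} and \textsc{Novotn\'y} and \textsc{Padula} \cite{NP} constructed steady flows past a body, without heat conduction, when the velocity at infinity and the other data are small; the wake is described in \cite{NP}. The plane case is treated in \cite{GNP}. Recently \textsc{Deguchi} \cite{Deg} obtained small steady and time-periodic solutions to \eqref{nsf} in exterior domains for a gas at rest at infinity. None of this reaches the sonic or supersonic range. There the far field has been computed formally or for the linearized equations, notably by \textsc{Ryzhov} \cite{Ryz} and \textsc{Shefter} \cite{She} for $M=1$, and by \textsc{Chong} and \textsc{Sirovich} \cite{CS} for $M>1$; see also \cite{HS}. The expected picture of a wake accompanied by a diffusing sound wave is due to these authors and their schools. We are not aware of a proof that solutions to the nonlinear equations conform to it, even for small data.

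We shall give such a proof for every $M>0$ and every solution with finite Dirichlet integral. For a rigid, thermally insulated body the result implies that, in local mean,
\[
\sup_{|x|=R}\big|p-\gamma^{-1}\big|\ \asymp\ R^{-5/4}\quad(M>1),\qquad
\sup_{|x|=R}\big|p-\gamma^{-1}\big|\ \asymp\ R^{-4/3}\quad(M=1).
\]
In particular, no choice of shape removes the sonic boom in a viscous gas. We also show that a supersonic flow approaches the uniform stream exponentially in all directions outside the Mach cone.

There are two difficulties. The density is not smoothed by the equations, and for $M\ge1$ the symbol of the linearized operator degenerates along the acoustic directions. As in \cite{GK}, we use Fourier analysis on the product of a circle and $\R^3$ and separate the time mean from the oscillatory part. We then retain only the low spatial frequencies of the mean. The relative entropy inequality (see \cite{FN}) shows that this smooth field controls all the rest of the solution locally, which reduces the problem to a scalar convolution inequality. The initial gain of integrability comes from the small-coefficient argument of \textsc{Galdi} \cite{G92}, \cite[Chapter X]{Gbook}. In it we replace the $L^q$ theory of the Oseen operator by a weak $L^2$ bound for the symbol, which holds for every $M>0$.

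\section{Statement of the main results}

Fix a period $\mathcal T>0$ and let $\T:=\R/\mathcal T\mathbb Z$, with Haar measure of total mass one. We write $B^R:=\{|x|>R\}$ and $v:=u-M\e_1$. The specific entropy and the dissipation are
\[
\mathsf s:=c_v\log(\theta\rho^{1-\gamma}),\qquad \mathfrak D:=S:\nabla u+\kappa|\nabla\theta|^2/\theta .
\]

\begin{defn}\label{leray}
A triple $(\rho,u,\theta)\in L^\infty(\T\times B^{R_0})$, with $\rho$ and $\theta$ bounded away from zero, is called a \emph{Leray solution} if
\begin{enumerate}
\item $\nabla u,\nabla\theta\in L^2(\T\times B^{R_0})$;
\item \eqref{nsf} holds in the sense of distributions, and \eqref{limit} holds uniformly outside a null set;
\item $\partial_t(\rho\mathsf s)+\Div(\rho\mathsf s u-\kappa\nabla\theta/\theta)\ge\mathfrak D/\theta$ in the sense of distributions.
\end{enumerate}
\end{defn}

Classical solutions satisfy the third condition with equality. No derivative of $\rho$ and no rate of convergence is required. Nothing is assumed inside the ball of radius $R_0$, so the shape of the body and the boundary conditions play no role.

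With $\hat x:=x/|x|$, the mean fluxes
\begin{equation}\label{fluxes}
\begin{aligned}
Q&:=\int_\T\int_{|x|=R}\rho u\cdot\hat x,\qquad
F:=-\int_\T\int_{|x|=R}\big(\rho v\,(u\cdot\hat x)+p\hat x-S\hat x\big),\\
H&:=\int_\T\int_{|x|=R}\big(\rho(c_v\theta+\tfrac12|v|^2)u+pv-Sv-\kappa\nabla\theta\big)\cdot\hat x
\end{aligned}
\end{equation}
have the same value for almost every $R>R_0$. For an impermeable body, $Q=0$ and $F$ is the mean force exerted by the gas.

The profile is built from three kernels. Put
\[
\mu_0:=\mu(1),\quad \mu_l:=\tfrac43\mu(1)+\mu_b(1),\quad \chi:=(\gamma-1)\kappa(1),\quad \beta:=\tfrac12\big(\mu_l+(\gamma-1)\chi\big).
\]
The Oseen tensor and its thermal analogue are
\[
\GO:=(I\Delta-\nabla\otimes\nabla)\frac1{4\pi M}\int_0^{\frac{M(|x|-x_1)}{2\mu_0}}\frac{1-\e^{-\tau}}\tau\dd\tau,\qquad
\GH:=\frac{\e^{-M(|x|-x_1)/2\chi}}{4\pi\chi|x|}.
\]
Let $\psi(\zeta):=\zeta\e^{-\zeta^2}$. For $M\ge1$ put $m:=\sqrt{M^2-1}$ and $n(x):=m\hat x-M\e_1$, and define the acoustic kernel by
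\begin{align}
\GA(x)&:=\frac{m^{1/4}\,|x|^{-5/4}}{4\pi^{3/2}\beta^{3/4}}\int_\R\psi\bigg(\frac{\sqrt m\,(m|x|-Mx_1)}{2\sqrt{\beta|x|}}+s^2\bigg)\dd s&&\text{if }M>1,\label{super}\\
\GA(x)&:=\frac{|x|^{-4/3}}{8\pi^{3/2}\beta}\int_0^\infty\psi\bigg(\frac{(s-2x_1|x|^{-2/3})\sqrt s}{4\sqrt\beta}\bigg)\dd s&&\text{if }M=1.\label{sonic}
\end{align}
Both integrals are bounded functions of $x$. For $M<1$ we set $\GA:=0$ and $n:=0$. Finally, we measure the size of a function near $x$ by
\[
[g]_x:=\bigg(\int_\T\int_{|y-x|<1}|g(t,y)|^2\dd y\dd t\bigg)^{1/2}.
\]

\begin{thm}\label{main}
Let $M>0$ and let $(\rho,u,\theta)$ be a Leray solution. Put
\[
\Lambda(x):=\GA(x)\big((\gamma-1)H-n(x)\cdot F\big),\qquad \Xi(x):=\GH(x)\big((\gamma-1)H-Q\big).
\]
Then
\begin{equation}\label{expansion}
\begin{aligned}
u&=M\e_1-\GO F+\Lambda n+\mathcal R_u,&\qquad p&=\gamma^{-1}+\Lambda+\mathcal R_p,\\
\theta&=1+(\gamma-1)\Lambda+\Xi+\mathcal R_\theta,&\rho&=1+\Lambda-\Xi+\mathcal R_\rho,
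\end{aligned}
\end{equation}
where $\mathcal R:=(\mathcal R_u,\mathcal R_p,\mathcal R_\theta,\mathcal R_\rho)$ satisfies
\begin{equation}\label{remainder}
[\mathcal R]_x\le C|x|^{-3/2}\log|x|\qquad\text{for }|x|\ge R_0+2 .
\end{equation}
If the solution is smooth and each of its derivatives is bounded outside some ball, then also $\sup_t|\mathcal R(t,x)|=O(|x|^{-3/2+\eps})$ for every $\eps>0$.
\end{thm}

The terms $\GO F$ and $\Xi$ are of order $|x|^{-1}$ in a paraboloid around the positive $x_1$-axis. For $M>1$, the term $\Lambda$ is concentrated within distance $|x|^{1/2}$ of the Mach cone $\{m|x|=Mx_1\}$, on which $n$ is the outer unit normal. For $M=1$, it is concentrated in the layer $|x_1|\lesssim|x|^{2/3}$. The profile is independent of time, so the whole oscillatory part of the flow belongs to the remainder.

The next two results describe the zone of silence and show that the acoustic term is really present.

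\begin{thm}\label{silence}
Let $M>1$, and let $\Sigma$ be a closed cone that meets $\{Mx_1\ge m|x|\}$ only at its vertex $0$. Every Leray solution satisfies $[(\rho-1,v,\theta-1)]_x\le C\e^{-c|x|}$ for $x\in\Sigma$ with $|x|\ge R_0+2$.
\end{thm}

\begin{cor}\label{boom}
Let $\Omega$ be the exterior of a smooth bounded body. Let $(\rho,u,\theta)\in C^2(\T\times\overline\Omega)$, with $\rho,\theta>0$, solve \eqref{nsf} in $\Omega$ and be a Leray solution outside a ball. Assume that $u$ and the normal derivative of $\theta$ vanish on $\partial\Omega$. Then $Q=0$ and $H=MF_1>0$. Moreover, for large $R$, the quantity $\sup_{|x|=R}[p-\gamma^{-1}]_x$ lies between two positive multiples of $R^{-5/4}$ if $M>1$, and of $R^{-4/3}$ if $M=1$.
\end{cor}

We do not prove the existence of large flows. The following proposition shows that Theorem \ref{main} has non-trivial instances at every Mach number.

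\begin{prop}\label{exist}
Let $M>0$. Every sufficiently small $(Q,F,H)\in\R^5$ is the flux of a steady classical Leray solution in $B^1$.
\end{prop}

\section{Notation}

We write $x=(x_1,x')$, $B_R:=\{|x|<R\}$ and $\langle x\rangle:=1+|x|$. Repeated indices are summed. The time mean of $g$ is $\bar g:=\int_\T g\dd t$, and convolutions are taken in the space variable. We use $\hat g(\xi):=\int g(x)\e^{-ix\cdot\xi}\dd x$ and polar coordinates $\xi=k\omega$ with $|\omega|=1$. The positive constants $C$ and $c$ may change from line to line. In Sections 5 and 6 they may depend on the solution.

For $0<\eps\le1$ and $x_0\in\R^3$ we put
\[
w(x):=(1+\eps|x-x_0|)^{-4},\qquad \|g\|_w:=\|wg\|_{L^2(\T\times\R^3)} .
\]
Then $|\nabla w|\le4\eps w$ and $|w(x)-w(x-y)|\le C\eps\langle y\rangle^5w(x-y)$. Translation by $y$ has norm at most $\langle y\rangle^4$ with respect to $\|\cdot\|_w$. Hence convolution with a Schwartz function is bounded for this norm, uniformly in $\eps$ and $x_0$.

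We shall use H\"ormander's theorem \cite[Theorem 1.11]{Hor}. If $1<p_1\le2\le p_2<\infty$, $1/s=1/p_1-1/p_2>0$, and $|\{|\mathfrak m|>\lambda\}|\le C\lambda^{-s}$ for all $\lambda>0$, then $\mathfrak m$ is a Fourier multiplier from $L^{p_1}(\R^3)$ to $L^{p_2}(\R^3)$.

\section{Reformulation and fundamental solution}

Put $a:=\sqrt{\gamma-1}$ and introduce $V=(\varpi,q,z)\in\R\times\R^3\times\R$ by
\[
\varpi:=p-\gamma^{-1}+\tfrac12a^2\rho|v|^2,\qquad q:=\rho v,\qquad z:=(\varpi-\rho+1)/a .
\]
These are affine functions of the conserved densities. They are smooth coordinates near the state at infinity, and
\begin{equation}\label{coords}
(\rho-1,\ v,\ \theta-1,\ p-\gamma^{-1})=(\varpi-az,\ q,\ a^2\varpi+az,\ \varpi)+O(|V|^2).
\end{equation}
System \eqref{nsf} becomes $\partial_tV+\partial_j\mathcal F_j=0$, where
\begin{equation}\label{flux}
\begin{aligned}
\mathcal F_j&:=M\delta_{1j}V+\big(\mathsf g_j,\ \ qv_j+(p-\gamma^{-1})\e_j-S\e_j,\ \ (\mathsf g_j-q_j)/a\big),\\
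\mathsf g&:=(\theta+\tfrac12a^2|v|^2)q-a^2(Sv+\kappa\nabla\theta).
\end{aligned}
\end{equation}
By \eqref{fluxes}, the mean flux of $\mathcal F$ through large spheres is
\begin{equation}\label{b}
b:=(a^2H,\ -F,\ aH-Q/a).
\end{equation}

Let $\mathsf PV:=(q,a^2\varpi+az)$, which is the linear part of $(v,\theta-1)$. The linearization of $\mathcal F_j$ is $(M\delta_{1j}+A_j)V-\mathsf B_{ij}\partial_i\mathsf PV$ with constant matrices $A_j$ and $\mathsf B_{ij}$. The steady linearized operator $L(D)$ has the symbol $L(\xi)=iM\xi_1+\mathcal A(\xi)$, where
\begin{equation}\label{symbol}
\begin{aligned}
\mathcal A(\xi)V&:=i\xi_jA_jV+\xi_i\xi_j\mathsf B_{ij}\mathsf PV\\
&=i\,(\xi\cdot q,\ \xi\varpi,\ 0)\\
&\quad+\big(\chi ak^2(a\varpi+z),\ \mu_0k^2q+(\mu_l-\mu_0)(\xi\cdot q)\xi,\ \chi k^2(a\varpi+z)\big).
\end{aligned}
\end{equation}

Define $\iota_\omega:\mathbb C^3\to\mathbb C^5$ by $\iota_\omega(\varpi,\alpha,z):=(\varpi,\alpha\omega,z)$, and let $\Pi_\perp:=\diag(0,I-\omega\otimes\omega,0)$. On the range of $\Pi_\perp$ the matrix $\mathcal A(k\omega)$ acts as $\mu_0k^2$. Moreover, $\mathcal A(k\omega)\iota_\omega=\iota_\omega\mathcal A_0(k)$ with
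\[
\mathcal A_0(k):=ik\begin{pmatrix}0&1&0\\1&0&0\\0&0&0\end{pmatrix}+k^2\begin{pmatrix}\chi a^2&0&\chi a\\0&\mu_l&0\\\chi a&0&\chi\end{pmatrix}.
\]
The first matrix has the simple eigenvalues $j=0,\pm1$, with unit eigenvectors $r_0=(0,0,1)$ and $r_{\pm1}=(1,\pm1,0)/\sqrt2$. Hence there is $k_0>0$ such that, for $|k|\le2k_0$, the matrix $\mathcal A_0(k)$ has analytic eigenvalues $\lambda_j(k)$ and eigenprojections $\Pi_j(k)$ with
\begin{equation}\label{eig}
\begin{gathered}
\lambda_0=\chi k^2+O(k^3),\qquad \lambda_{\pm1}=\pm ik+\beta k^2+O(k^3),\\
\operatorname{Re}\lambda_j\ge ck^2,\qquad \Pi_j(0)=r_j\otimes r_j .
\end{gathered}
\end{equation}
With $\mathsf R:=\diag(1,-1,1)$ we have $\mathcal A_0(-k)=\mathsf R\mathcal A_0(k)\mathsf R$, and therefore
\begin{equation}\label{parity}
\lambda_{-1}(k)=\lambda_1(-k),\qquad \Pi_{-1}(k)=\mathsf R\Pi_1(-k)\mathsf R,\qquad \iota_{-\omega}=\iota_\omega\mathsf R .
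\end{equation}

Fix a radial Schwartz function $\eta$ with $\hat\eta=1$ for $k\le k_0/2$ and $\hat\eta=0$ for $k\ge k_0$. We define the low-frequency fundamental solution $E$ and Green function $G$ by
\[
\hat E:=\hat\eta L^{-1},\qquad \hat G(t,\xi):=\hat\eta(\xi)\e^{-t\mathcal A(\xi)} .
\]
Since $k^{-2}$ is locally integrable, Fubini's theorem gives
\begin{equation}\label{EG}
E(x)=\int_0^\infty G(t,x-Mt\e_1)\dd t .
\end{equation}

\begin{lem}\label{multiplier}
Let $2<r<\infty$ and $1/r_*=1/r+1/2$. For every multi-index $\alpha$, the function $\partial^\alpha E$ belongs to $L^r\cap L^\infty$, and convolution with it is bounded from $L^{r_*}$ to $L^r$. Moreover, $\xi\hat E\in L^2\cap L^3$ and
\begin{equation}\label{logE}
\int_{S^2}|\hat E(k\omega)|^2\dd\omega\le Ck^{-3},\qquad \int_{B_R}|E|^2\le C\log R\quad(R\ge2).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eig},
\[
|\hat E(k\omega)|\le C\sum_{j=-1}^1\frac1{k\,(|M\omega_1+j|+k)} .
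\]
The variable $\omega_1$ is uniformly distributed on $[-1,1]$. This gives the first bound in \eqref{logE}, the assertion on $\xi\hat E$, and
\[
|\{|\hat E|>\lambda\}|\le C\int_0^{C\lambda^{-1/2}}\frac{k^2}{k\lambda}\dd k\le C\lambda^{-2}.
\]
As $\hat E$ has compact support, the statements on $\partial^\alpha E$ follow from the Hausdorff-Young inequality and H\"ormander's theorem. By the first bound in \eqref{logE}, the frequencies $k\ge1/R$ contribute at most $C\log R$ to $\|E\|_2^2$, and the frequencies $k\le1/R$ contribute at most $CR^{-3/2}$ to $\|E\|_\infty$. The second bound follows.
\end{proof}

We next compare $G$ with two explicit kernels. Let $G^{\mathrm w}$ be the kernel with Fourier transform $\e^{-\mu_0k^2t}\Pi_\perp+\e^{-\chi k^2t}\diag(0,0,1)$, and let
\[
G^{\mathrm s}(t,y):=\frac{\psi\big(\varphi/\sqrt{4\beta t}\big)}{8\pi^{3/2}\beta t^2}\ \mathbf r\otimes\mathbf r,\qquad
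\varphi:=\frac{|y|^2-t^2}{2t},\qquad \mathbf r:=(1,y/t,0).
\]
Estimates of the following type go back to \textsc{Hoff} and \textsc{Zumbrun} \cite{HZ} and \textsc{Liu} and \textsc{Wang} \cite{LW}. We prove the version that we need.

\begin{lem}\label{green}
We have $|G^{\mathrm w}|\le C(t+|y|^2)^{-3/2}$ and
\begin{align}
|G|+|\nabla G|+|G^{\mathrm w}|+|G^{\mathrm s}|&\le C|y|^{-3}&&\text{if }|y|\ge\max(2t,1),\label{g1}\\
|\nabla G|+|G-G^{\mathrm w}-G^{\mathrm s}|&\le Ct^{-5/2}+C(t+|y|^2)^{-2}&&\text{if }t\ge1 .\label{g2}
\end{align}
\end{lem}

\begin{proof}
Write $G=G^0+G^{\mathrm a}$, where $G^{\mathrm a}$ is the contribution of $\lambda_{\pm1}$. Suppose that a symbol satisfies $|\partial^\alpha\mathfrak m|\le C_\alpha k^{l-|\alpha|}\e^{-ck^2t}$ with $l\in\{0,1\}$. A dyadic decomposition bounds its kernel by
\[
C\sum_{\lambda\in2^{\mathbb Z}}\lambda^{3+l}(1+\lambda|y|)^{-5}\e^{-c\lambda^2t}\le C(t+|y|^2)^{-(3+l)/2}.
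\]
By \eqref{eig}, this applies with $l=0$ to $G^0$ and $G^{\mathrm w}$, and with $l=1$ to $\nabla G^0$ and $G^0-G^{\mathrm w}$.

Put $r:=|y|$. If $r\ge2t$ or $r\le t/2$, then $|\varphi|\ge3\max(r,t)^2/8t$. Thus $G^{\mathrm s}$ satisfies \eqref{g1}, and it is $O(t^{-5/2})$ for $t\ge1$ and $r\le t/2$.

It remains to treat $G^{\mathrm a}$. By \eqref{parity}, its two terms combine into one integral over $k\in\R$, so that
\[
G^{\mathrm a}(t,y)=-\frac1{4\pi^2}\int_{S^2}\iota_\omega\Theta''(t,\omega\cdot y)\iota_\omega^\top\dd\omega,\qquad
\Theta(t,s):=\frac1{2\pi}\int_\R\e^{iks-t\lambda_1(k)}\Pi_1(k)\hat\eta(|k|)\dd k .
\]
Primes denote derivatives in $s$. With $\tau:=1+t$, the $j$-th derivative of $\e^{-t(\lambda_1(k)-ik)}$ is $O(\tau^{j/2}\e^{-ck^2t})$. Integration by parts therefore gives
\begin{equation}\label{theta}
|\partial_s^l\Theta|\le C_{l,N}\,\tau^{-(l+1)/2}\big(1+|s-t|/\sqrt\tau\big)^{-N}\qquad\text{for all }l,N\ge0 .
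\end{equation}
In particular, $|G^{\mathrm a}|+|\nabla G^{\mathrm a}|\le Ct^{-5/2}$ for $t\ge1$ and $r\le t/2$.

For the other values of $r$, we integrate over the circles $\omega\cdot\hat y=\zeta$. The entries of $G^{\mathrm a}$ become sums of integrals $\int_{-1}^1P(\zeta)\Theta''_{ij}(t,r\zeta)\dd\zeta$, where $P$ is a polynomial of degree at most three with bounded coefficients. The same holds for $\nabla G^{\mathrm a}$ with $\Theta'''$ in place of $\Theta''$. We integrate by parts twice and use $\int(|\Theta|+|\Theta'|)\dd s\le C$ to obtain
\begin{align*}
\Big|G^{\mathrm a}+\frac{\iota_{\hat y}\Theta'(t,r)\iota_{\hat y}^\top}{2\pi r}\Big|&\le C\Big(\frac{|\Theta'(t,-r)|}r+\sum_\pm\frac{|\Theta(t,\pm r)|}{r^2}+\frac1{r^3}\Big),\\
|\nabla G^{\mathrm a}|&\le C\sum_\pm\Big(\frac{|\Theta''(t,\pm r)|}r+\frac{|\Theta'(t,\pm r)|}{r^2}\Big)+\frac C{r^3}.
\end{align*}
Together with \eqref{theta} this proves \eqref{g1}, and hence \eqref{g2} for $r\ge2t$.

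Now let $t\ge1$ and $t/2\le r\le2t$. Both right-hand sides above are $O(t^{-5/2})$. If we replace $\e^{-t\lambda_1}\Pi_1\hat\eta$ by $\e^{-t(ik+\beta k^2)}\Pi_1(0)$, we change $\Theta'$ by at most $C\int k^2\e^{-ck^2t}\dd k\le Ct^{-3/2}$. The resulting Gaussian integral yields
\[
G^{\mathrm a}=\frac{\psi\big((r-t)/\sqrt{4\beta t}\big)}{8\pi^{3/2}\beta rt}\,(1,\hat y,0)\otimes(1,\hat y,0)+O(t^{-5/2}).
\]
We have $\varphi-(r-t)=(r-t)^2/2t$ and $|\hat y-y/t|=|r-t|/t$, and $\varphi$ lies between $\frac34(r-t)$ and $\frac32(r-t)$. The first term therefore differs from $G^{\mathrm s}$ by at most
\[
Ct^{-2}\Big(\frac{|r-t|}t+\frac{(r-t)^2}{t^{3/2}}\Big)\e^{-c(r-t)^2/t}\le Ct^{-5/2}.\qedhere
\]
\end{proof}

\begin{lem}\label{fund}
For $|x|\ge M+2$ and $R\ge1$,
\begin{gather}
E=\diag(0,\GO,\GH)+\GA\,(1,n,0)\otimes(1,n,0)+O(|x|^{-3/2}),\label{e1}\\
|E(x)|\le C(|x|+|x'|^2)^{-1}+C|x|^{-5/4},\label{e2}\\
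|\nabla E(x)|\le C|x|^{-3/2},\qquad \|\nabla E\|_{L^2(B^R)}\le CR^{-1/2}.\label{e3}
\end{gather}
\end{lem}

\begin{proof}
We use \eqref{EG} with $y=x-Mt\e_1$ and put $t_0:=|x|/(M+2)$. For $t\le t_0$ we have $|y|\ge2t_0$. By \eqref{g1}, this range contributes $O(|x|^{-2})$ to the time integrals of $G$, $\nabla G$, $G^{\mathrm w}$ and $G^{\mathrm s}$. For $t\ge t_0$,
\[
t+|y|^2\ge c\big(|x|+|x'|^2+(x_1-Mt)^2\big).
\]
The time integral of $G^{\mathrm w}$ is the classical representation of $\diag(0,\GO,\GH)$, and we see that it is $O((|x|+|x'|^2)^{-1})$. From \eqref{g2} we obtain
\[
|\nabla E|+\Big|E-\diag(0,\GO,\GH)-\int_{t_0}^\infty G^{\mathrm s}\dd t\Big|\le C|x|^{-3/2}.
\]

For the second bound in \eqref{e3} we may assume $R\ge M+2$. Split \eqref{EG} at $t_R:=R/(M+2)$. On $B^R$, the gradient of the first part is at most $CR|x|^{-3}$ by \eqref{g1}, and so has $L^2$ norm at most $CR^{-1/2}$. The gradient of the second part has the symbol $i\xi\hat E\e^{-t_RL}$. By \eqref{logE}, its squared $L^2$ norm is at most $C\int_0^\infty k\e^{-ck^2t_R}\dd k\le C/R$.

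We are left with the integral of $G^{\mathrm s}$. Along the line $y=x-Mt\e_1$,
\[
\varphi=\frac{|x|^2}{2t}-Mx_1+\frac{M^2-1}2\,t,\qquad \mathbf r=(1,\ x/t-M\e_1,\ 0).
\]
For $t\ge t_0$ the vector $\mathbf r$ is bounded, and $t^{-2}|\psi(\varphi/\sqrt{4\beta t})|\le Ct^{-1}(t_0+\varphi^2)^{-1}$.

If $M<1$, then $|\varphi'|\ge(1-M^2)/2$. Taking $\varphi$ as the variable of integration, we find that the integral is $O(|x|^{-3/2})$.

If $M=1$, then $|\varphi'|=|x|^2/2t^2$. Replacing $\mathbf r$ by $(1,-\e_1,0)$ causes an error of at most
\[
C\int_{t_0}^\infty\frac{|x|\dd t}{t^2(t_0+\varphi^2)}\le\frac C{|x|}\int_\R\frac{\dd\varphi}{t_0+\varphi^2}\le C|x|^{-3/2}.
\]
We restore the range $t\le t_0$ at the cost $O(|x|^{-2})$ and substitute $t=|x|^{4/3}/s$. This gives \eqref{sonic}.

If $M>1$, put $t_*:=|x|/m>t_0$, $d:=m|x|-Mx_1$ and $s:=m(t-t_*)/\sqrt{2t}$. Then $s$ increases with $t$ and $\varphi=d+s^2$. Choose $t_1=C|x|>t_*$ such that $\varphi\ge m^2t/4$ for $t\ge t_1$. The range $t\ge t_1$ is exponentially small in $|x|$. On $[t_0,t_1]$ write $G^{\mathrm s}\dd t=\mathcal K(t,d+s^2)\dd s$, where
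\[
\mathcal K(t,\varphi):=\frac{\psi(\varphi/\sqrt{4\beta t})}{8\pi^{3/2}\beta t^2}\,\frac{(2t)^{3/2}}{m(t+t_*)}\ \mathbf r(t)\otimes\mathbf r(t).
\]
There $|\partial_t\mathcal K|\le C|x|^{-5/2}\e^{-c\varphi^2/|x|}$ and $|t-t_*|\le C|x|^{1/2}|s|$. Freezing the first argument at $t_*$ thus causes an error of at most
\[
C|x|^{-2}\int_\R|s|\,\e^{-c(d+s^2)^2/|x|}\dd s\le C|x|^{-3/2}.
\]
Since $\varphi\ge c|x|$ at $t_0$ and $t_1$, the frozen integral can be extended to all $s\in\R$ with an exponentially small error. Now $\mathbf r(t_*)=(1,n,0)$, and rescaling $s$ by $(4\beta t_*)^{1/4}$ gives \eqref{super}. This proves \eqref{e1}, and \eqref{e2} follows.
\end{proof}

The last linear estimate controls everything except the low frequencies of the time mean. It is a quantitative form of the coupling condition of \textsc{Shizuta} and \textsc{Kawashima} \cite{SK}. Put $\mathcal L_0:=\partial_t+M\partial_1+A_j\partial_j$.

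\begin{lem}\label{high}
There are $\eps_1>0$ and $C$ with the following property. Let $\eps\le\eps_1$, and suppose that
\[
\mathcal L_0Z=\partial_jT_j+g,\qquad \mathsf PZ=X+T_0\qquad\text{on }\T\times\R^3,
\]
where $Z$, $\nabla X$, $g$ and $T=(T_0,\dots,T_3)$ have finite norm $\|\cdot\|_w$. Then
\[
\|Z\|_w\le C\big(\|\eta*\bar Z\|_w+\|\nabla X\|_w+\|T\|_w+\|g\|_w\big).
\]
\end{lem}

\begin{proof}
For $(\tau,\xi)\in\R^4$ and $V\in\mathbb C^5$,
\begin{equation}\label{elliptic}
(|\tau|+|\xi|)|V|\le C\big(|(\tau+M\xi_1+\xi_jA_j)V|+|\xi||\mathsf PV|\big).
\end{equation}
By homogeneity and compactness, it suffices to show that $V=0$ when the right-hand side vanishes and $(\tau,\xi)\ne0$. This is clear if $\xi=0$. Otherwise $q=0$, the momentum row gives $\varpi=0$, and then $z=0$.

Apply \eqref{elliptic} to the Fourier transform of $wZ$ on $\T\times\R^3$, so that $\tau\in\frac{2\pi}{\mathcal T}\mathbb Z$. The symbol of $Z\mapsto Z-\eta*\bar Z$ is bounded and vanishes for small $|\tau|+|\xi|$. Since $|\nabla w|\le4\eps w$, Plancherel's theorem gives
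\[
\|wZ-\eta*(w\bar Z)\|_2\le C\big(\|\nabla X\|_w+\|T\|_w+\|g\|_w+\eps\|Z\|_w\big).
\]
Finally, $\|\eta*(w\bar Z)-w\,(\eta*\bar Z)\|_2\le C\eps\|Z\|_w$. For small $\eps$ the terms with the factor $\eps$ are absorbed.
\end{proof}

\section{Proof of the main theorem}

Let a Leray solution be given. Choose $R_1>R_0$ such that $|V|\le\delta$ on $\T\times B^{R_1}$. The small number $\delta$ will be fixed below and does not depend on the solution. Let $\phi_1$ be a smooth radial cut-off function that vanishes on $B_{R_1+1}$ and equals one on $B^{R_1+2}$. Write $\mathbf 1$ for the indicator function of $B_{R_1+3}$, and put
\[
U:=\phi_1V,\qquad X:=\phi_1(v,\theta-1),\qquad h:=|\nabla(u,\theta)|\,1_{B^{R_1}}+\mathbf 1\in L^2(\T\times\R^3).
\]
By \eqref{coords} and \eqref{flux}, on all of $\T\times\R^3$ we have
\begin{equation}\label{local}
\mathcal L_0U=f-\partial_j\big(\mathcal Q_j(U)+\mathcal D_j\big),\qquad X=\mathsf PU+\mathcal Q_0(U)+O(\mathbf 1).
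\end{equation}
Here $\mathcal Q_0,\dots,\mathcal Q_3$ are fixed smooth functions that vanish to second order at $0$, and
\[
f:=\mathcal F_j\partial_j\phi_1,\qquad \mathcal D_j=-\mathsf B_{ij}\partial_iX+O(|U|h+\mathbf 1h).
\]
Note that $|f|\le C\mathbf 1h$, that $|\nabla X|+|\mathcal D|\le Ch$, and that $\int\bar f=b$. We split
\[
U=Y+Z,\qquad Y:=\eta*\bar U .
\]
The field $Y$ is smooth, independent of time, bounded by $\|\eta\|_1\delta$, and tends to zero at infinity.

\begin{lem}\label{osc}
If $\delta$ is small and $\eps\le\eps_1$, then $\|Z\|_w+\|\nabla Y\|_w\le C\|h\|_w$, with $C$ independent of $\eps$ and $x_0$. In particular, $Z\in L^2(\T\times\R^3)$, $\nabla Y\in L^2(\R^3)$ and $Y\in L^6(\R^3)$.
\end{lem}

\begin{proof}
In this proof, $C_0$ denotes constants that are independent of $\delta$ and of the solution. Let $\Delta_{s,y}g:=g(\cdot+s,\cdot+y)-g$ and
\[
\mathfrak o:=\sup_{s\in\T,\ |y|\le1}\|\Delta_{s,y}U\|_w .
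\]
This is finite because $U$ is bounded. Dividing a long translation into short ones, we obtain
\begin{equation}\label{shifts}
\|\Delta_{s,y}U\|_w\le C_0\langle y\rangle^5\mathfrak o,\qquad \|\Delta_{s,y}\mathcal Q(U)\|_w\le C_0\delta\langle y\rangle^5\mathfrak o .
\end{equation}
Since $\int\eta=1$ and $\int\nabla\eta=0$, it follows that
\[
\|Z\|_w\le C_0\mathfrak o,\qquad \|\nabla\eta*\overline{\mathcal Q(U)}\|_w\le C_0\delta\mathfrak o .
\]
The momentum row of $\mathcal L_0Y$ is $M\partial_1Y_q+\nabla Y_\varpi$. Hence $|\nabla Y|\le C_0(|\nabla\mathsf PY|+|\mathcal L_0Y|)$. Averaging \eqref{local} in time and convolving with $\eta$, we deduce
\begin{equation}\label{gradY}
\|\nabla Y\|_w\le C_0\delta\mathfrak o+C\|h\|_w .
\end{equation}

Now apply Lemma \ref{high} to $\Delta_{s,y}U$ with $|y|\le1$, using the differences of the two identities in \eqref{local}. The low-frequency term is $\Delta_{0,y}Y$, whose norm is at most $C_0\|\nabla Y\|_w$. By \eqref{shifts} and \eqref{gradY},
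\[
\mathfrak o\le C_0\delta\mathfrak o+C\|h\|_w .
\]
We fix $\delta$ such that $C_0\delta\le\frac12$, and such that \eqref{coords} defines coordinates on the ball of radius $\|\eta\|_1\delta$. The estimate follows. For the last assertion, let $\eps\to0$ and use Sobolev's inequality.
\end{proof}

The entropy inequality provides an estimate in the opposite direction. Let $V_*$ be a constant with $|V_*|\le\|\eta\|_1\delta$, and mark the corresponding state by an asterisk. Put
\begin{align*}
\mathcal H_*&:=\rho\big(c_v\theta+\tfrac12|u-u_*|^2\big)-\theta_*\rho\mathsf s-\big(c_v\theta_*-\theta_*\mathsf s_*+p_*/\rho_*\big)\rho+p_*,\\
\mathcal J_*&:=\mathcal H_*u+(p-p_*)(u-u_*)-S(u-u_*)-\kappa(1-\theta_*/\theta)\nabla\theta .
\end{align*}
A linear combination of \eqref{nsf} and the entropy inequality gives
\begin{equation}\label{rel}
\partial_t\mathcal H_*+\Div\mathcal J_*+\theta_*\mathfrak D/\theta\le0 .
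\end{equation}
By Gibbs' relation, $\mathcal H_*$ vanishes to second order at $V_*$. Thus
\[
|\mathcal J_*|\le C|V-V_*|^2+C|V-V_*|h\qquad\text{on }B^{R_1}.
\]
For a compactly supported vector field, the traceless symmetric part of the gradient has squared $L^2$ norm at least half that of the full gradient. We apply this to $\phi(u-u_*)$ and test \eqref{rel} with $\phi^2$. For every Lipschitz function $\phi=\phi(x)$ with compact support in $B^{R_1}$ we get
\begin{equation}\label{cacc}
c\iint\phi^2|\nabla(u,\theta)|^2\le\iint\mathcal J_*\cdot\nabla\phi^2+C\iint|\nabla\phi|^2|V-V_*|^2 .
\end{equation}

\begin{lem}\label{slave}
There is $\eps\in(0,\eps_1]$ such that, for all $x_0$ and all $V_*$ as above,
\[
\|Z\|_w+\|h\|_w\le C\|Y-V_*\|_w+C\langle x_0\rangle^{-4}.
\]
\end{lem}

\begin{proof}
In \eqref{cacc} take $\phi=w\phi_2$, where $\phi_2$ vanishes on a neighborhood of $\overline{B_{R_1+2}}$ and equals one on $B^{R_1+3}$. A cut-off at infinity can be removed, since $w\in L^2$ and $V$ is bounded. Young's inequality gives
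\[
\|h\|_w^2\le C\eps\|U-V_*\|_w^2+C\sup_{B_{R_1+3}}w^2,
\]
with $C$ independent of $\eps$. By Lemma \ref{osc}, $\|U-V_*\|_w\le\|Y-V_*\|_w+C\|h\|_w$. We fix $\eps$ so small that the term $\|h\|_w$ is absorbed, and use Lemma \ref{osc} once more.
\end{proof}

From now on $\eps$ has this value. Let $w_0(x):=\langle x\rangle^{-8}$ and $K:=|\nabla E|*w_0$. By Lemma \ref{multiplier} and \eqref{e3},
\begin{equation}\label{K}
K(x)\le C\langle x\rangle^{-3/2},\qquad \|K\|_{L^2(B^R)}\le C(1+R)^{-1/2}\quad(R\ge0).
\end{equation}
H\"older's inequality on dyadic shells and interpolation then give, for $R\ge1$,
\begin{equation}\label{K2}
K\in L^s\quad(s>3/2),\qquad \|K\|_{L^1(B_R)}\le CR,\qquad \|K\|_{L^8(B^R)}\le CR^{-5/4}.
\end{equation}

\begin{lem}\label{integral}
We have $Y\in L^r(\R^3)$ for every $r>2$, and
\begin{equation}\label{scalar}
|Y-Eb|\le CK+CK*|Y|^2 .
\end{equation}
\end{lem}

\begin{proof}
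By \eqref{local},
\begin{equation}\label{eqY}
L(D)Y=\eta*\big(\bar f+\partial_j\bar N_j+\partial_i\partial_j\bar N_{ij}\big),
\end{equation}
where
\[
N_j=-\mathcal Q_j(U)+O(|U|h+h^2),\qquad N_{ij}=\mathsf B_{ij}\mathcal Q_0(U)+O(h^2).
\]
We have $\mathcal Q(U)=\mathcal Q(Y)+O(|Y||Z|+|Z|^2)$ and $|\nabla\mathcal Q(Y)|\le C|Y||\nabla Y|$. By Lemma \ref{osc}, the right-hand side of \eqref{eqY} can therefore be written as $\sum_{|\alpha|\le2}\partial^\alpha\eta*g_\alpha$ with
\[
|g_\alpha|\le\mathfrak h_2|Y|+\mathfrak h_1,\qquad \mathfrak h_2\in L^2(\R^3),\quad \mathfrak h_1\in L^1(\R^3).
\]
Dividing $g_\alpha$ in proportion to these two terms, we write $g_\alpha=\mathsf M_\alpha Y+g_\alpha'$ with matrices $|\mathsf M_\alpha|\le\mathfrak h_2$ and with $|g'_\alpha|\le\mathfrak h_1$.

Two fields in $L^6$ whose Fourier transforms are supported in $\{k\le k_0\}$, and which have the same image under $L(D)$, are equal. Indeed, the transform of their difference is supported at the origin. Since $g_\alpha\in L^{3/2}+L^1$, Lemma \ref{multiplier} shows that $Y=\sum\partial^\alpha E*g_\alpha$. Hence, for any $R$,
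\[
Y=\mathcal SY+Y_1,\qquad \mathcal SY:=\sum_\alpha\partial^\alpha E*\big(1_{B^R}\mathsf M_\alpha Y\big),
\]
where $Y_1$ is a sum of convolutions of $\partial^\alpha E$ with integrable functions. In particular, $Y_1\in L^r$ for all $r>2$. Given $r\in(2,\infty)$, Lemma \ref{multiplier} bounds the norm of $\mathcal S$ on $L^r$ and on $L^6$ by $C\|\mathfrak h_2\|_{L^2(B^R)}$. For large $R$ this is at most $\frac12$, and then $Y=\sum_{l\ge0}\mathcal S^lY_1\in L^r$.

Now $|N|\le C(|Y|^2+|Z|^2+h^2)$, so $\bar N\in L^{3/2}+L^1$. The same uniqueness argument gives
\[
Y=E*\bar f+\partial_jE*\bar N_j+\partial_i\partial_jE*\bar N_{ij}.
\]
Since $\hat E$ has compact support, $\partial_jE$ and $\partial_i\partial_jE$ are convolutions of $\partial_jE$ with Schwartz functions. They are therefore bounded by $CK$. Lemma \ref{slave} with $V_*=0$ says that
\[
w_0*\overline{|Z|^2+h^2}\le Cw_0*|Y|^2+Cw_0 .
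\]
It follows that $K*\overline{|N|}\le CK*|Y|^2+CK$. Finally, $\bar f$ has compact support and integral $b$, and $K(x+y)\le\langle y\rangle^8K(x)$. Hence $|E*\bar f-Eb|\le CK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to consider large $|x|$. Put $R:=|x|/2$ and split $K*|Y|^2(x)=I_1+I_2$, where $I_1$ is the integral over $|x-y|<R$. In $I_1$ we have $|y|>R$. By \eqref{K2} and Lemma \ref{integral},
\[
I_2\le\|K\|_{L^8(B^R)}\|Y\|_{16/7}^2\le CR^{-5/4}.
\]
Let $\mathfrak a(R):=\sup_{B^R}|Y|$. Then $I_1\le\|K\|_{5/3}\|Y\|_{L^{5/2}(B^R)}\,\mathfrak a(R)$, and the middle factor tends to zero. By \eqref{scalar} and \eqref{e2}, we obtain $\mathfrak a(2R)\le CR^{-1}+\frac14\mathfrak a(R)$ for large $R$. Iteration gives
\begin{equation}\label{first}
|Y(x)|\le C\langle x\rangle^{-1}.
\end{equation}
Next,
\[
I_1\le\|K\|_{14/9}\Big(\mathfrak a(R)^{7/2}\int|Y|^{21/10}\Big)^{5/14}\le CR^{-5/4}.
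\]
With \eqref{scalar} and \eqref{e2} this yields
\begin{equation}\label{second}
|Y(y)|^2\le C(R+|y'|^2)^{-2}+CR^{-5/2}\qquad\text{for }|y|>R .
\end{equation}
Moreover, $K\in L^2\cap L^{5/3}$ and $|Y|^2\in L^{10/9}$. So $Y-Eb\in L^2$ by \eqref{scalar} and Young's inequality. By \eqref{logE},
\begin{equation}\label{logY}
\int_{B_r}|Y|^2\le C\log r\qquad(r\ge2).
\end{equation}

We estimate $I_1$ and $I_2$ a final time. In $I_2$ we have $|x-y|\ge c(R+|y|)$. By \eqref{K} and \eqref{logY},
\[
I_2\le C\int(R+|y|)^{-3/2}|Y(y)|^2\dd y\le CR^{-3/2}\log R .
\]
In $I_1$ we insert \eqref{second}. Its last term contributes $CR^{-3/2}$ by \eqref{K2}. The function $(R+|y'|^2)^{-2}$ has $L^2$ norm at most $Cr^{1/2}R^{-3/2}$ on any ball of radius $r$. By \eqref{K}, the unit ball around $x$ and each of the $O(\log R)$ dyadic shells around $x$ thus contribute at most $CR^{-3/2}$. We conclude that
\begin{equation}\label{Yfinal}
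|Y(x)-E(x)b|\le C|x|^{-3/2}\log|x| .
\end{equation}

We now return to the full solution. By \eqref{Yfinal} and \eqref{e3},
\[
|Y(y)-Y(x)|\le C\langle y-x\rangle\,|x|^{-3/2}\log|x|\qquad\text{for }|y-x|\le R .
\]
As $Y$ is bounded, the region $|y-x|>R$ contributes only $O(R^{-5/2})$ to $\|Y-Y(x)\|_w$ when $x_0=x$. Lemma \ref{slave} with $x_0=x$ and $V_*=Y(x)$ therefore gives
\begin{equation}\label{Zfinal}
[Z]_x\le C|x|^{-3/2}\log|x| .
\end{equation}
For large $|x|$ we have $V=Y+Z$, and $|V|^2\le C|x|^{-2}+C|Z|$ by \eqref{first}. Thus \eqref{expansion} and \eqref{remainder} follow from \eqref{coords}, \eqref{b}, \eqref{e1}, \eqref{Yfinal} and \eqref{Zfinal}.

If all derivatives of the solution are bounded outside a ball, the same is true of $Z$. The interpolation inequality on $\T\times\{|y-x|<1\}$ then gives $|Z(t,x)|\le C_\epsilon[Z]_x^{1-\epsilon}$ for every $\epsilon\in(0,1)$. This proves the pointwise statement.
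\end{proof}

\section{Proof of the complementary results}

Write $\mathcal H$ and $\mathcal J$ for $\mathcal H_*$ and $\mathcal J_*$ with $V_*=0$. By \eqref{logY} and Lemma \ref{osc},
\begin{equation}\label{noflux}
\frac1R\int_\T\int_{B_{2R}\setminus B_R}\big(|V|^2+h^2\big)\to0\qquad\text{as }R\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{silence}]
Taylor expansion and \eqref{coords} give
\[
2\mathcal H=|v|^2+\gamma^{-1}(\rho-1)^2+c_v(\theta-1)^2+O(|V|^3)=|V|^2+O(|V|^3).
\]
Let $\omega$ be a unit vector with $M\omega_1>1$. Since $|\varpi q|\le\frac12|V|^2$, there is $R_2>R_1+3$ such that
\[
\mathcal J\cdot\omega\ge c|V|^2-C|V|h\qquad\text{on }B^{R_2}.
\]
In \eqref{cacc} take $\phi=\phi_3\phi_4\Upsilon$ with $\Upsilon:=\min(\e^{-\epsilon\omega\cdot x},N)$. Here $\phi_3$ vanishes on $B_{R_2}$ and equals one on $B^{R_2+1}$, while $\phi_4$ cuts off between the radii $R$ and $2R$. The terms containing $\nabla\phi_3$ are bounded independently of $N$ and $R$. Those containing $\nabla\phi_4$ tend to zero as $R\to\infty$, by \eqref{noflux}. Hence
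\[
c\iint\phi^2h^2+c\epsilon\iint_{\Upsilon<N}\phi^2|V|^2\le C\iint_{\Upsilon<N}\phi^2\big(\epsilon|V|h+\epsilon^2|V|^2\big)+C+o(1).
\]
For small $\epsilon$ the integral on the right is absorbed. Letting $R\to\infty$ and then $N\to\infty$, we find that $\e^{-\epsilon\omega\cdot x}V$ is square integrable outside a ball. So $[V]_x\le C\e^{\epsilon\omega\cdot x}$.

The cone $\{Mx_1\ge m|x|\}$ has half-angle $\arcsin(1/M)$, and the admissible $\omega$ fill the open cone of complementary half-angle. Every unit vector in $\Sigma$ therefore has a negative scalar product with some admissible $\omega$. By compactness, finitely many $\omega$ suffice.
\end{proof}

\begin{proof}[Proof of Corollary \ref{boom}]
We move the integrals \eqref{fluxes} to $\partial\Omega$, where $u=0$ and $v=-M\e_1$. This gives $Q=0$ and $H=MF_1$. The mean flux of $\mathcal J$ from the body into the gas also equals $MF_1$. Now \eqref{rel} holds with equality in $\Omega$. Integrating it and using \eqref{noflux}, we obtain
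\[
MF_1=\int_\T\int_\Omega\mathfrak D/\theta,
\]
which is a form of the drag formula of \textsc{Oswatitsch} \cite{Osw}. If this integral vanished, $u(t,\cdot)$ would be a conformal Killing field, hence a polynomial. This is incompatible with $u=0$ on $\partial\Omega$ and $u\to M\e_1$. Thus $F_1>0$.

The upper bounds follow from Theorem \ref{main}. For the lower bounds, choose $x$ with $|x|=R$, $m|x|=Mx_1$ and $x'\cdot F'=0$. Then
\[
(\gamma-1)H-n(x)\cdot F=\big((\gamma-1)M+M^{-1}\big)F_1>0 .
\]
At such a point the integral in \eqref{super} equals $\int_\R\psi(s^2)\dd s>0$, and the one in \eqref{sonic} equals $\int_0^\infty\psi(s^{3/2}/4\sqrt\beta)\dd s>0$. On the unit ball around $x$ these quantities change by $o(1)$. The remainder \eqref{remainder} is of lower order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Define $b$ by \eqref{b}, and fix $\phi_0\in C_0^\infty(B_{1/2})$ with integral one. It suffices to solve $\partial_j\mathcal F_j=b\phi_0$ in $\R^3$. In terms of $W=(\sigma,v,\vartheta):=(\rho-1,v,\theta-1)$, the non-conservative form of this system is
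\[
\tilde LW+(v\cdot\nabla\sigma,0,0)=g(W),
\]
where
\begin{align*}
\tilde LW:=\big(&M\partial_1\sigma+\Div v,\\
&M\partial_1v+\gamma^{-1}\nabla(\sigma+\vartheta)-\mu_0\Delta v-(\mu_l-\mu_0)\nabla\Div v,\\
&M\partial_1\vartheta+a^2\Div v-\gamma\chi\Delta\vartheta\big).
\end{align*}
By \eqref{coords}, $\tilde L$ is conjugate to $L(D)$ by a constant matrix. Apart from source terms, the first component of $g(W)$ is $-\sigma\Div v$. The others consist of terms of size $|W||\nabla W|$, $|\nabla W|^2$ and $|W||\nabla^2(v,\vartheta)|$, with coefficients that are smooth in $W$. In the spaces
\[
\mathcal X:=\{W\in L^3:\ \nabla\sigma\in H^2,\ \nabla(v,\vartheta)\in H^3\},\qquad \mathcal Y:=L^{6/5}\cap(H^3\times H^2\times H^2),
\]
Sobolev's inequality gives $\|g(W)\|_{\mathcal Y}\le C(|b|+\|W\|_{\mathcal X}^2)$ for small $W$.

Let $J$ be a self-adjoint Friedrichs mollifier and let $\|\tilde W\|_{\mathcal X}\le\delta_1$. Put $\mathcal TW:=(J(\tilde v\cdot\nabla J\sigma),0,0)$; this operator is bounded from $\mathcal X$ to $\mathcal Y$. We claim that, for small $\delta_1$,
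\begin{equation}\label{apriori}
\|W\|_{\mathcal X}\le C\|g\|_{\mathcal Y}\qquad\text{whenever }W\in\mathcal X\text{ and }\tilde LW+\mathcal TW=g,
\end{equation}
with $C$ independent of $J$.

For the low frequencies, Lemma \ref{multiplier} with $r=3$, the fact that $\xi\hat E\in L^3$, and the bound $\|\mathcal TW\|_{6/5}\le\|\tilde v\|_3\|\nabla\sigma\|_2$ give
\[
\|\eta*W\|_{\mathcal X}\le C\|g\|_{\mathcal Y}+C\delta_1\|W\|_{\mathcal X}.
\]
For the high frequencies, note that the first-order part of $\tilde L$ is skew-symmetric in the scalar product with weights $(\gamma^{-1},1,c_v)$. Apply $\partial^\alpha$ with $1\le|\alpha|\le3$ and pair with $\partial^\alpha W$. In the transport term we integrate by parts once, which removes the derivative of highest order. This gives
\[
\|\nabla^2(v,\vartheta)\|_{H^2}^2\le C\|g\|_{\mathcal Y}\|W\|_{\mathcal X}+C\delta_1\|W\|_{\mathcal X}^2 .
\]
The momentum equation bounds $\|\nabla\sigma\|_{H^2}$ by $C\|\nabla(v,\vartheta)\|_{H^3}+C\|g\|_{\mathcal Y}$. Since $\|W-\eta*W\|_{H^1}\le C\|\nabla W\|_2$, these three estimates imply \eqref{apriori}.

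For $\mathcal T=0$, the same estimates, read frequency by frequency, show that the symbol of $\tilde L$ is invertible for $\xi\ne0$ and that $\tilde L^{-1}:\mathcal Y\to\mathcal X$ is bounded. By \eqref{apriori}, the operators $I+s\mathcal T\tilde L^{-1}$, $0\le s\le1$, are uniformly bounded below on $\mathcal Y$. The method of continuity shows that the linear problem in \eqref{apriori} is uniquely solvable.

Now send $\tilde W$ to the solution with $g=g(\tilde W)$. If first $\delta_1$ and then $|b|$ are small, this map preserves the closed ball of radius $\delta_1$ in $\mathcal X$. The ball is convex and compact in $C^1_{\mathrm{loc}}$, and the map is continuous for this topology by uniqueness. The Schauder-Tychonoff theorem gives a fixed point. By the same compactness we may let $J$ tend to the identity. The limit $W\in\mathcal X$ is a classical solution, tends to zero uniformly, and has finite Dirichlet integral. Its flux is $b$ by the divergence theorem.
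\end{proof}

\end{document}
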